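\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\B}{\mathcal{B}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\fl}[2]{\lfloor #1\rfloor_{#2}}
\newcommand{\rs}{\mathord{\upharpoonright}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{Which Calkin algebras have outer automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\K_\lambda$ be the closed ideal of $\B(\ell^2(\kappa))$ generated by the operators of rank less than $\lambda$. Farah, McKenney and Schimmerling found $2^{\kappa^+}$ outer automorphisms of $\B(\ell^2(\kappa))/\K_\kappa$ when $\kappa$ is regular and uncountable and $2^\kappa=\kappa^+$. We weaken their hypothesis, extend their theorem to singular cardinals under $\square_\kappa$, and show that for regular $\kappa$ its conclusion is independent of ZFC. For $\lambda<\kappa$ we prove in ZFC that all automorphisms of $\B(\ell^2(\kappa))/\K_\lambda$ are inner. In particular, the Calkin algebra of a nonseparable Hilbert space has no outer automorphisms.
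\end{abstract}

\maketitle

\section{Introduction}
\label{intro}

Given infinite cardinals $\lambda\le\kappa$, let $\K_\lambda$ be the norm closure in $\B(\ell^2(\kappa))$ of the set of operators of rank less than $\lambda$, and put
\[
  \Q(\kappa,\lambda)=\B(\ell^2(\kappa))/\K_\lambda .
\]
The ideals $\K_\lambda$ exhaust the nontrivial closed ideals of $\B(\ell^2(\kappa))$ (\cite{G}, \cite{L}), and $\Q(\kappa,\aleph_0)$ is the usual \emph{Calkin algebra}. An automorphism of $\Q(\kappa,\lambda)$ is \emph{inner} if it is conjugation by a unitary of that algebra, and \emph{outer} otherwise. For $\kappa=\aleph_0$, outer automorphisms exist under the Continuum Hypothesis, by Phillips and Weaver (\cite{PW}), and do not exist under Todor\v cevi\'c's Axiom TA, by Farah (\cite{F.C}).

Two papers deal with uncountable $\kappa$. Farah (\cite{F.AC}) showed that all automorphisms of $\Q(\kappa,\aleph_0)$ are inner for $\kappa=\aleph_1$ under $\mathrm{MA}+\mathrm{TA}$, and for every $\kappa$ under the Proper Forcing Axiom. In the other direction, Farah, McKenney and Schimmerling (\cite{FMS}) showed that $\Q(\kappa,\kappa)$ has $2^{\kappa^+}$ outer automorphisms if $\kappa$ is regular and $2^\kappa=\kappa^+$. Both papers leave open whether a nonseparable Hilbert space can consistently have a Calkin algebra with an outer automorphism. The survey \cite[\S8]{FGVV} repeats this problem, and its Question~8.1 asks about outer automorphisms for uncountable $\lambda\le\kappa$.

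More is known about the Boolean algebras $\mathcal P(\kappa)/[\kappa]^{<\lambda}$. Shelah and Stepr\=ans (\cite{SS1}) and Larson and McKenney (\cite{LM}) gave conditions under which their automorphisms are trivial off a small set. On the other hand, there can be nontrivial automorphisms of $\mathcal P(\kappa)/\mathrm{fin}$ that are trivial on every set of size less than $\kappa$. This is due to Shelah and Stepr\=ans for $\kappa=\aleph_1$ (\cite{SS2}) and to Po\'or and Zhang for inaccessible $\kappa$ (\cite{PZ}). The model of \cite{PZ} has a nontrivial automorphism of $\mathcal P(\kappa)/[\kappa]^{<\lambda}$ for every infinite $\lambda\le\kappa$.

We strengthen the main theorem of \cite{FMS}, and then show that it neither extends to smaller ideals nor is provable in ZFC.

\begin{theorem}
  \label{large.intro}
  Let $\kappa$ be an uncountable cardinal, and assume one of the following.
  \begin{enumerate}
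    \item[(a)] $\kappa$ is regular, and the club filter on $\kappa$ has a base of size $\kappa^+$.
    \item[(b)] $\kappa$ is singular, $2^\kappa=\kappa^+$, and $\square_\kappa$ holds.
  \end{enumerate}
  Then $\Q(\kappa,\kappa)$ has $2^{\kappa^+}$ outer automorphisms. In case \textup{(a)} they can be chosen so that none of their nonzero powers is inner.
\end{theorem}

\begin{theorem}
  \label{small.intro}
  If $\lambda<\kappa$ are infinite cardinals, then every automorphism of $\Q(\kappa,\lambda)$ is inner. In particular, every automorphism of the Calkin algebra of a nonseparable Hilbert space is inner.
\end{theorem}

\begin{theorem}
  \label{forcing.intro}
  If $\kappa$ is uncountable and $\kappa^{<\kappa}=\kappa$, then in some cofinality-preserving forcing extension every automorphism of $\Q(\kappa,\kappa)$ is inner. In particular, the existence of an outer automorphism of $\Q(\aleph_1,\aleph_1)$ is independent of ZFC.
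\end{theorem}

For regular $\kappa$, hypothesis (a) follows from $2^\kappa=\kappa^+$. It is strictly weaker, because it is preserved by ccc forcing. It therefore allows $2^\kappa$ to be arbitrarily large, and it allows $2^\kappa=2^{\kappa^+}$, in which case outer automorphisms cannot be found by counting as they are in \cite{FMS}. Theorem~\ref{small.intro} uses no axioms beyond ZFC. It removes the forcing axioms from the nonseparable results of \cite{F.AC} and answers the question above in the negative. Since GCH and every $\square_\kappa$ hold in $L$, our results and \cite{PW} give a complete classification there.

\begin{corollary}
  Assume $V=L$. For all infinite $\lambda\le\kappa$, the algebra $\Q(\kappa,\lambda)$ has an outer automorphism if and only if $\lambda=\kappa$.
\end{corollary}

We do not know whether $\square_\kappa$ can be omitted from (b).

We now fix notation. Hilbert spaces are complex and automorphisms preserve adjoints. The \emph{rank} of an operator is the dimension of the closure of its range. We use the symbol $\K_\lambda$ on any Hilbert space, and write $[x]$ for the class of $x$ in the quotient under discussion. The standard basis of $\ell^2(\kappa)$ is $(e_t)_{t<\kappa}$, and $p_A$ is the projection onto $\ell^2(A)$ for $A\subseteq\kappa$. For $f:\kappa\to\T$, the unitary $u_f$ is given by $u_fe_t=f(t)e_t$. As usual, $\Ad u$ is the map $x\mapsto uxu^*$.

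By the spectral theorem, $x\notin\K_\lambda$ if and only if $x$ is bounded below on some subspace of dimension $\lambda$. Consequently, for $\lambda<\kappa$, the ideal $\K_{\lambda^+}/\K_\lambda$ is the smallest nonzero closed ideal of $\Q(\kappa,\lambda)$, and no nonzero element annihilates it. If $\cf\lambda>\omega$, then $x\in\K_\lambda$ if and only if $x$ has rank less than $\lambda$. On $\ell^2(\kappa)$ this means that $x=p_Axp_A$ for some $A$ with $|A|<\lambda$.

\section{Large ideals}
\label{sec:large}

This section contains the proof of Theorem~\ref{large.intro}, and all classes are taken modulo $\K_\kappa$. Following \cite[\S1]{F.C} and \cite{FMS}, we glue together conjugations by diagonal unitaries. The first two lemmas adapt the corresponding lemmas of \cite{FMS} to arbitrary partitions.

\begin{definition}
  Let $P$ be a partition of $\kappa$. We call $P$ \emph{fine} if its classes are countable. We write $\D[P]$ for the algebra of operators that commute with $p_A$ for every $A\in P$. For a function $f$ on $\kappa$, let $\Var(f,P)$ be the union of the classes of $P$ on which $f$ is not constant. We say that $f$ is \emph{almost constant on $P$} if $|\Var(f,P)|<\kappa$.
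\end{definition}

The connected components of a graph with countable degrees are countable. Hence any two fine partitions have a common fine coarsening. Since each row and column of an operator has countable support, it also follows that any two operators lie in $\D[P]$ for a single fine $P$.

\begin{lemma}
  \label{gluing}
  Let $\kappa$ be uncountable.
  \begin{enumerate}
    \item If $f,g:\kappa\to\T$ and $f/g$ is almost constant on $P$, then $[u_fxu_f^*]=[u_gxu_g^*]$ for all $x\in\D[P]$.
    \item Let partitions $P_\beta$ and functions $f_\beta:\kappa\to\T$ be given for $\beta<\kappa^+$. Suppose that every fine partition refines some $P_\beta$, and that $f_\beta/f_\alpha$ is almost constant on $P_\alpha$ whenever $\alpha<\beta$. Then there is an automorphism $\Phi$ of $\Q(\kappa,\kappa)$ such that $\Phi[x]=[u_{f_\beta}xu_{f_\beta}^*]$ whenever $x\in\D[P_\beta]$.
  \end{enumerate}
\end{lemma}

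\begin{proof}
  For (1), let $S=\Var(f/g,P)$. Then $u_{f/g}$ commutes with $x(1-p_S)$, so its commutator with $x$ has range inside $\ell^2(S)$.

  For (2), part (1) shows that $[u_{f_\beta}xu_{f_\beta}^*]$ is the same for all $\beta$ with $x\in\D[P_\beta]$. Any two operators lie in a common $\D[P_\beta]$, so we obtain a $*$-homomorphism from $\B(\ell^2(\kappa))$ to $\Q(\kappa,\kappa)$ with kernel $\K_\kappa$. It is onto because $\Ad u_{f_\beta}$ maps $\D[P_\beta]$ onto itself.
\end{proof}

\begin{lemma}
  \label{diagonal}
  Let $\kappa$ be regular and uncountable.
  \begin{enumerate}
    \item If $[x]$ commutes with every $[p_A]$, then $[x]$ is the class of a diagonal operator. If $[x]$ is also unitary, then $[x]=[u_f]$ for some $f:\kappa\to\T$.
    \item If the classes of $P$ have size less than $\kappa$, then the converse of Lemma~\ref{gluing}\textup{(1)} holds.
  \end{enumerate}
\end{lemma}

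\begin{proof}
  For (1), take a maximal family of pairwise disjoint pairs $(s,t)$ with $s\neq t$ and $\langle xe_s,e_t\rangle\ne0$. Let $A$ be the set of first coordinates. The operator $(1-p_A)xp_A\in\K_\kappa$ has a nonzero entry at each pair, so there are fewer than $\kappa$ pairs. By maximality, $x$ is diagonal outside their union. If $[x]$ is unitary, then all but fewer than $\kappa$ diagonal entries have modulus one.

  For (2), suppose that $\kappa$ many classes each contain a pair on which $f/g$ takes two values. Let $x\in\D[P]$ interchange the two basis vectors of each chosen pair and fix the others. Then $u_fxu_f^*-u_gxu_g^*$ has $\kappa$ nonzero rows.
\end{proof}

In the regular case we use nonnegative integer exponents in place of the signs used in \cite{FMS}. They behave somewhat like the number of steps in one of Todor\v cevi\'c's walks (\cite{T.W}), and their nonnegativity gives a direct proof that the automorphisms are outer. A countable precedent is the construction of a nontrivial coherent family of functions from $\mathfrak d=\aleph_1$ in \cite{DSV}.

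\begin{proof}[Proof of Theorem~\ref{large.intro}\textup{(a)}]
  Let $\{E_\beta:\beta<\kappa^+\}$ be a base of clubs, and fix $\sigma:\kappa^+\to\{1,2\}$. For $\beta<\kappa^+$ we construct a club $C_\beta\subseteq\kappa$ containing $0$ and a function $F_\beta:\kappa\to\omega$, both depending only on $\sigma\rs\beta$. Write $\fl t\beta$ for the largest element of $C_\beta$ that is at most $t$. We require the following.
  \begin{enumerate}
    \item[(i)] $F_\beta$ vanishes on $C_\beta$.
    \item[(ii)] For $\alpha<\beta$ there is $\epsilon=\epsilon(\alpha,\beta)<\kappa$ such that $C_\beta\setminus\epsilon\subseteq C_\alpha$ and
    \[
      F_\beta(t)=F_\alpha(t)+F_\beta(\fl t\alpha)\qquad\text{whenever }\fl t\alpha\ge\epsilon .
    \]
    \item[(iii)] $C_{\beta+1}=\{0\}\cup(\lim(C_\beta)\cap E_\beta)$, and $F_{\beta+1}$ has the value $\sigma(\beta)$ on the unbounded set $C_\beta\setminus C_{\beta+1}$.
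  \end{enumerate}

  Begin with $C_0=\kappa$ and $F_0=0$. At a successor stage define $C_{\beta+1}$ by (iii), and put
  \[
    F_{\beta+1}(t)=
    \begin{cases}
      F_\beta(t)+\sigma(\beta)&\text{if }\fl t\beta\notin C_{\beta+1},\\
      F_\beta(t)&\text{otherwise.}
    \end{cases}
  \]
  Then (i) and (iii) hold, and so does (ii) with $\epsilon(\beta,\beta+1)=0$. If $\alpha<\beta$ and $\gamma=\fl t\alpha\ge\epsilon(\alpha,\beta)$, then $\fl t\beta=\fl\gamma\beta$. So $F_{\beta+1}-F_\beta$ has the same value at $t$ and $\gamma$, and we can take $\epsilon(\alpha,\beta+1)=\epsilon(\alpha,\beta)$.

  At a limit stage, write $\beta$ as a continuous increasing union of sets $D_\delta$ $(\delta<\kappa)$ of size less than $\kappa$, with $D_0=\emptyset$. By diagonal intersection there is a club $C_\beta\ni0$ such that every $\delta\in C_\beta$ satisfies
  \[
    \delta\in C_\alpha\ \text{ for all }\alpha\in D_\delta,\qquad
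    \epsilon(\alpha,\alpha')\le\delta\ \text{ for all }\alpha<\alpha'\text{ in }D_\delta .
  \]
  Fix $t<\kappa$ and let $\delta=\fl t\beta$. If $D_\delta$ is empty, put $F_\beta(t)=0$. Otherwise, for $\alpha<\alpha'$ in $D_\delta$ we have $\delta\le\fl t{\alpha'}\le\fl t\alpha$. A nonincreasing sequence of ordinals stabilizes, so $\fl t\alpha$ is constant on a final segment of $D_\delta$. For $\alpha<\alpha'$ in this segment, $\fl t\alpha\in C_{\alpha'}$, and so (i) and (ii) give $F_{\alpha'}(t)=F_\alpha(t)$. Let $F_\beta(t)$ be this final value.

  Condition (i) is inherited. To check (ii) for $\alpha<\beta$, choose $\epsilon\in C_\beta$ with $\alpha\in D_\epsilon$. Then $C_\beta\setminus\epsilon\subseteq C_\alpha$. Suppose $\gamma=\fl t\alpha\ge\epsilon$. Then $\fl t\beta=\fl\gamma\beta=\delta$ for some $\delta\ge\epsilon$, and for all sufficiently large $\alpha'\in D_\delta$,
  \[
    F_\beta(t)=F_{\alpha'}(t)=F_\alpha(t)+F_{\alpha'}(\gamma)=F_\alpha(t)+F_\beta(\gamma).
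  \]
  This completes the construction.

  Let $P_\beta$ be the partition of $\kappa$ into the fibres of $t\mapsto\fl t\beta$. For a fine partition $P$, the ordinals that are unions of classes of $P$ form a club. So by (iii), $P$ refines some $P_\beta$. Fix $\zeta\in\T$ of infinite order and let $f_\beta(t)=\zeta^{F_\beta(t)}$. By (ii), Lemma~\ref{gluing} yields an automorphism $\Phi_\sigma$.

  Suppose that $\sigma$ and $\sigma'$ first differ at $\beta$. They give the same clubs $C_\beta$ and $C_{\beta+1}$, and their functions $F_{\beta+1}$ agree on $C_{\beta+1}$ but differ everywhere on $C_\beta\setminus C_{\beta+1}$. So $\Phi_\sigma\neq\Phi_{\sigma'}$ by Lemma~\ref{diagonal}(2). The following claim now finishes the proof.

  \begin{claim}
    For $n\ge1$, the automorphism $\Phi_\sigma^n$ is outer.
  \end{claim}
  \begin{proof}
    Suppose it is inner. It fixes every $[p_A]$, so by Lemma~\ref{diagonal} it equals $\Ad[u_f]$ for some $f$ such that $f/f_\beta^n$ is almost constant on $P_\beta$ for every $\beta$. Since $\mathbb Q$ is divisible, there is a group homomorphism $\chi:\T\to\mathbb Q$ with $\chi(\zeta^n)=1$. Put $F=\chi\circ f$. For each $\beta$ we then have
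    \begin{equation}
      \label{limit}
      F(t)=F(\fl t\beta)+F_\beta(t)\qquad\text{for all sufficiently large }t .
    \end{equation}
    Let $R$ be the set of values that $F$ takes unboundedly often. Since $F$ has countable range, there is a club $C$ such that $F$ maps $[\delta,\delta')$ onto $R$ whenever $\delta<\delta'$ are in $C$. Choose $\beta$ with $C_\beta\subseteq C\cup\{0\}$. As $F_\beta\ge0$, equation \eqref{limit} shows that $R$ has a least element and that $F(\delta)=\min R$ for all large $\delta\in C_\beta$.

    Now take a large $\gamma\in C_\beta\setminus C_{\beta+1}$. Both $\gamma$ and $\fl\gamma{\beta+1}$ are large elements of $C_\beta$, so $F$ has the same value at both. But \eqref{limit} for $\beta+1$ says that these values differ by $\sigma(\beta)\ne0$.
  \end{proof}
\end{proof}

For singular $\kappa$ we need a theorem of Todor\v cevi\'c (\cite[\S2]{T.P}, \cite[Chapter~7]{T.W}). If $\square_\kappa$ holds, then there is $\rho:[\kappa^+]^2\to\kappa$ such that for $\alpha<\beta<\gamma<\kappa^+$ and $\nu<\kappa$,
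\begin{gather*}
  \rho(\alpha,\gamma)\le\max\{\rho(\alpha,\beta),\rho(\beta,\gamma)\},\qquad
  \rho(\alpha,\beta)\le\max\{\rho(\alpha,\gamma),\rho(\beta,\gamma)\},\\
  |\{\xi<\beta:\rho(\xi,\beta)\le\nu\}|\le|\nu|+\aleph_0 .
\end{gather*}
We combine this with ultrafilter limits, which \cite{FMS} uses at stages of small cofinality.

\begin{proof}[Proof of Theorem~\ref{large.intro}\textup{(b)}]
  Let $\mu=\cf\kappa$, and let $\kappa_i$ $(i<\mu)$ be a strictly increasing sequence of cardinals cofinal in $\kappa$, with $\kappa_0\ge\mu$. Put $D^i_\beta=\{\alpha<\beta:\rho(\alpha,\beta)\le\kappa_i\}$. These sets increase with $i$, have union $\beta$, and satisfy $|D^i_\beta|\le\kappa_i$. The two inequalities for $\rho$ give
  \begin{equation}
    \label{cohere}
    D^i_\alpha=D^i_\beta\cap\alpha\qquad\text{whenever }\alpha\in D^i_\beta .
  \end{equation}
  List the fine partitions as $R_\beta$ $(\beta<\kappa^+)$, and fix $\sigma:\kappa^+\to\{0,1\}$. We construct fine partitions $P_\beta$ coarsening $R_\beta$, and functions $f_\beta:\kappa\to\{\pm1\}$, so that
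  \begin{equation}
    \label{bound}
    |\Var(f_\alpha f_\beta,P_\xi)|\le\kappa_i\qquad\text{whenever }\xi\le\alpha\text{ are in }D^i_\beta .
  \end{equation}

  At stage $\beta$, choose increasing sets $X_i$ $(i<\mu)$ with union $\kappa$ and $|X_i|=\kappa_i$ such that
  \begin{itemize}
    \item $X_i$ is a union of classes of $P_\xi$, for each $\xi\in D^i_\beta$;
    \item $X_i\supseteq\Var(f_\alpha f_{\alpha'},P_\xi)$ for all $\xi\le\alpha<\alpha'$ in $D^i_\beta$.
  \end{itemize}
  This is possible because, by \eqref{cohere} and the inductive hypothesis, each set in the second item has size at most $\kappa_i$. Put
  \[
    Y_i=X_i\setminus\bigcup_{j<i}X_j,\qquad A_i=\bigcup_{j<i}D^j_\beta .
  \]
  If $A_i\ne\emptyset$, choose an ultrafilter $\mathcal U_i$ on $A_i$ containing all its nonempty final segments, and let $g(t)=\lim_{\alpha\to\mathcal U_i}f_\alpha(t)$ for $t\in Y_i$. If $A_i=\emptyset$, let $g=1$ on $Y_i$. Let $h$ equal $1$ on $Y_i$ for even $i$, and $-1$ for odd $i$. Define $f_\beta=gh^{\sigma(\beta)}$.

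  To verify \eqref{bound}, let $\xi\le\alpha$ be in $D^j_\beta$, and let $Z$ be a class of $P_\xi$ not contained in $X_j$. By the first item, $Z\subseteq Y_i$ for some $i>j$. Every $\alpha'>\alpha$ in $A_i$ lies in $D^{j'}_\beta$ for some $j'$ with $j\le j'<i$. Since $Z$ misses $X_{j'}$, the second item shows that $f_\alpha f_{\alpha'}$ is constant on $Z$. Passing to the limit, $f_\alpha g$ is constant on $Z$, and so is $h$. Thus $\Var(f_\alpha f_\beta,P_\xi)\subseteq X_j$, as required.

  Since $|Y_{i+1}|=\kappa_{i+1}$, the function $h$ takes each of its values $\kappa$ times. So there is an involution $\pi$ of $\kappa$ with $h\circ\pi=-h$. Let $P_\beta$ be a fine partition coarsening both $R_\beta$ and the partition into orbits of $\pi$. We make all choices so that $g$, $h$, $\pi$ and $P_\beta$ depend only on $\sigma\rs\beta$.

  By \eqref{bound} with $\xi=\alpha$, Lemma~\ref{gluing} yields an automorphism $\Phi_\sigma$. Suppose that $\sigma$ and $\sigma'$ first differ at $\beta$, and let $x\in\D[P_\beta]$ be the unitary induced by the involution $\pi$ of that stage. Then $u_hxu_h^*=-x$, so $\Phi_\sigma[x]=-\Phi_{\sigma'}[x]\ne0$. We therefore have $2^{\kappa^+}$ automorphisms, of which at most $|\B(\ell^2(\kappa))|=2^\kappa=\kappa^+$ are inner.
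\end{proof}

\section{Small ideals}
\label{sec:small}

We turn to Theorem~\ref{small.intro}. The Hilbert space is written as a tensor product $\mathcal H_0\otimes\mathcal L$, and in any quotient of $\B(\mathcal H_0\otimes\mathcal L)$ we abbreviate
\[
  \hat x=[x\otimes1],\qquad\tilde a=[1\otimes a].
\]
The plan is to make a given automorphism fix the elements $\tilde a$, first modulo the next larger ideal and then exactly. Passing to a larger ideal, and then collecting many disjoint counterexamples into one, is a strategy used by Larson and McKenney for Boolean algebras (\cite[\S3]{LM}). They assume that the automorphism is trivial modulo the larger ideal. Here the tensor decomposition takes the place of that assumption.

\begin{lemma}
  \label{straighten}
  Let $\mu\le\kappa$ be regular and uncountable. Let $\mathcal L$ have infinite dimension less than $\mu$, and let $m_{ij}$ be the matrix units for an orthonormal basis of $\mathcal L$. The following hold in $\B(\ell^2(\kappa)\otimes\mathcal L)/\K_\mu$.
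  \begin{enumerate}
    \item If $\tilde m_{ii}y\tilde m_{jj}=0$ for all $i,j$, then $y=0$.
    \item If $y$ commutes with every $\tilde a$, then $y=\hat x$ for some $x\in\B(\ell^2(\kappa))$.
    \item For each automorphism $\Theta$ there is a unitary operator $u$ on $\ell^2(\kappa)\otimes\mathcal L$ such that $\Ad[u]\circ\Theta$ fixes every $\tilde a$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Fewer than $\mu$ subspaces of dimension less than $\mu$ have a closed span of dimension less than $\mu$. This gives (1). For (2), choose $x$ with $\tilde m_{00}y\tilde m_{00}=\hat x\tilde m_{00}$ and apply (1) to $y-\hat x$.

  For (3), lift $\Theta(\tilde m_{ij})$ to an operator $n_{ij}$. The operators $n_{ij}n_{kl}-\delta_{jk}n_{il}$ and $n_{ij}^*-n_{ji}$ lie in $\K_\mu$. Their ranges are therefore contained in one closed subspace of dimension less than $\mu$ that reduces all the $n_{ij}$. Redefining each $n_{ij}$ to be zero on this subspace, we may assume that the $n_{ij}$ are matrix units.

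  Let $n=\sum_in_{ii}$. The element $\Theta^{-1}[1-n]$ is annihilated by every $\tilde m_{ii}$, so $1-n\in\K_\mu$ by (1). Thus $n$ has rank $\kappa$, and so does $n_{00}$, because $\dim\mathcal L<\kappa$. Choose $v_0$ with $v_0^*v_0=n_{00}$ and $v_0v_0^*=1\otimes m_{00}$, and put
  \[
    v=\sum_i(1\otimes m_{i0})v_0n_{0i}.
  \]
  Then $v^*v=n$, $vv^*=1$ and $vn_{ij}v^*=1\otimes m_{ij}$. Take a closed subspace $M\supseteq\ker v$ such that $M$ and $M\ominus\ker v$ have the same infinite dimension, less than $\mu$. Replacing $v\rs M$ by a unitary from $M$ onto $v[M]$ gives a unitary $u$ with $[u]=[v]$.

  Now $\Theta'=\Ad[u]\circ\Theta$ fixes every $\tilde m_{ij}$. Since $m_{ii}am_{jj}$ is a scalar multiple of $m_{ij}$, part (1) applies to $\Theta'(\tilde a)-\tilde a$.
\end{proof}

For $\lambda=\aleph_0$ the next lemma is a case of the theorem of Johnson and Parrott (\cite{JP}). We give a proof that works for every $\lambda$.

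\begin{lemma}
  \label{commutant}
  Let $\mathcal H_0\neq0$, and let $\mathcal L$ have infinite dimension $\lambda$. Then $x\mapsto\hat x$ is an isomorphism from $\B(\mathcal H_0)$ onto the commutant of $\{\tilde a:a\in\B(\mathcal L)\}$ in $\B(\mathcal H_0\otimes\mathcal L)/\K_\lambda$.
\end{lemma}

\begin{proof}
  If $x\eta\ne0$, then $x\otimes1$ is bounded below on $\eta\otimes\mathcal L$. So the map is an injective $*$-homomorphism, and its range is closed. Let $[z]$ be in the commutant and let $\varepsilon>0$. It is enough to find $x$ with $\|[z]-\hat x\|\le\varepsilon$.

  Choose isometries $s_\xi$ $(\xi<\lambda)$ of $\mathcal L$ with orthogonal ranges. Put $S_\xi=1\otimes s_\xi$ and $z_\xi=S_\xi^*zS_\xi$, so that $[z_\xi]=[z]$. Note that
  \[
    \inf_{\xi<\lambda}\|S_\xi^*yS_\xi\|=0\qquad\text{for all }y\in\K_\lambda .
  \]
  It suffices to check this when $y$ has rank less than $\lambda$. In that case the norms tend to $0$ if $\lambda=\aleph_0$, and fewer than $\lambda$ of them are nonzero if $\lambda>\aleph_0$.

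  We claim that for some $\xi$,
  \[
    \|z_\xi(1\otimes a)-(1\otimes a)z_\xi\|\le\varepsilon\qquad\text{whenever }\|a\|\le1 .
  \]
  Otherwise choose a counterexample $a_\xi$ for each $\xi$, and let $a=\sum_\xi s_\xi a_\xi s_\xi^*$. Then $y=z(1\otimes a)-(1\otimes a)z$ belongs to $\K_\lambda$, although $\|S_\xi^*yS_\xi\|>\varepsilon$ for every $\xi$.

  Fix such a $\xi$. For each finite-dimensional $N\subseteq\mathcal L$, average $(1\otimes u)z_\xi(1\otimes u)^*$ over the compact group of unitaries $u$ that fix $N^\perp$ pointwise. These averages lie within $\varepsilon$ of $z_\xi$. A weak cluster point of the resulting net commutes with $1\otimes a$ for every $a$ of finite rank. It therefore has the form $x\otimes1$, and $\|z_\xi-x\otimes1\|\le\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{small.intro}]
  Let $\dim\mathcal L=\lambda$, and identify $\Q(\kappa,\lambda)$ with $\Q=\B(\ell^2(\kappa)\otimes\mathcal L)/\K_\lambda$. Let $\I=\K_{\lambda^+}/\K_\lambda$. Each $j\in\I$ has a \emph{support}, by which we mean a set $A\subseteq\kappa$ with $|A|\le\lambda$ and $j=\hat p_Aj\hat p_A$.

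  Let $\Phi$ be an automorphism of $\Q$. It preserves the smallest nonzero closed ideal $\I$, so it induces an automorphism of $\Q/\I$. Apply Lemma~\ref{straighten}(3) with $\mu=\lambda^+$. After composing $\Phi$ with an inner automorphism, we have
  \[
    d(a):=\Phi(\tilde a)-\tilde a\in\I\qquad\text{for all }a\in\B(\mathcal L).
  \]
  The main point is that a single small set controls all of these errors.

  \begin{claim}
    \label{uniform}
    There is $S\subseteq\kappa$ with $|S|\le\lambda$ such that $\hat p_{\kappa\setminus S}\,d(a)\,\hat p_{\kappa\setminus S}=0$ for all $a\in\B(\mathcal L)$.
  \end{claim}
  \begin{proof}
    Suppose not. For $\xi<\lambda^+$ we choose $a_\xi\in\B(\mathcal L)$ and sets $A_\xi,B_\xi\subseteq\kappa$ of size $\lambda$, with all of these sets pairwise disjoint, such that
    \begin{equation}
      \label{swap}
      \hat p_{A_\xi}d(a_\xi)\hat p_{A_\xi}\ne0,\qquad\hat p_{B_\xi}d(a_\xi)\hat p_{B_\xi}=0 .
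    \end{equation}
    At stage $\xi$, let $S$ be the union of the sets chosen earlier. Take $a_\xi$ witnessing that the claim fails for $S$, and let $T$ be a support of $d(a_\xi)$. Choose $A_\xi\supseteq T\setminus S$ disjoint from $S$, and then $B_\xi$ disjoint from $S\cup A_\xi$.

    Let $y$ be the unitary on $\ell^2(\kappa)$ induced by a permutation that interchanges $A_\xi$ and $B_\xi$ for every $\xi$. Since $\hat y$ commutes with each $\tilde a$, it commutes with each $\Phi(\tilde a)$ modulo $\I$. Hence $\Phi^{-1}(\hat y)$ commutes with each $\tilde a$ modulo $\I$. By Lemma~\ref{straighten}(2), there are $x\in\B(\ell^2(\kappa))$ and $j\in\I$ such that
    \[
      \hat y=\Phi(\hat x)+j .
    \]
    Now $\hat y$ commutes with $\tilde a$, and $\Phi(\hat x)$ commutes with $\Phi(\tilde a)$. So for every $a$,
    \[
      \hat y\,d(a)-d(a)\,\hat y=j\,\Phi(\tilde a)-\Phi(\tilde a)\,j .
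    \]
    The element $j$ does not depend on $a$. Choose $\xi<\lambda^+$ such that $A_\xi\cup B_\xi$ misses a support of $j$. Put $a=a_\xi$, and multiply the last equation by $\hat p_{B_\xi}$ on the left and $\hat p_{A_\xi}$ on the right. The right side vanishes. The left side becomes
    \[
      \hat y\,\hat p_{A_\xi}d(a_\xi)\hat p_{A_\xi}-\hat p_{B_\xi}d(a_\xi)\hat p_{B_\xi}\,\hat y,
    \]
    which is nonzero by \eqref{swap}.
  \end{proof}

  \begin{claim}
    After composing $\Phi$ with a further inner automorphism, we may assume that it fixes every $\tilde a$ and every $\hat x$.
  \end{claim}
  \begin{proof}
    Let $p=p_{\kappa\setminus S}$, with $S$ as in Claim~\ref{uniform}. If $a$ is unitary, then the compression $\hat p\Phi(\tilde a)\hat p=\hat p\tilde a$ is a unitary of $\hat p\Q\hat p$. This forces the unitary $\Phi(\tilde a)$ to commute with $\hat p$. By linearity,
    \[
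      \hat p\,\Phi(\tilde a)=\Phi(\tilde a)\,\hat p=\hat p\,\tilde a\qquad\text{for all }a .
    \]
    By Lemma~\ref{commutant}, $\Phi^{-1}(\hat p)=\hat q$ for a projection $q$ on $\ell^2(\kappa)$. Since $1-\hat q\in\I$, the rank of $q$ is $\kappa$. Choose isometries $v_1,v_2$ of $\ell^2(\kappa)$ with $v_1v_1^*=p$ and $v_2v_2^*=q$. Then $W=\hat v_1^*\Phi(\hat v_2)$ is a unitary of $\Q$, and
    \[
      W\Phi(\tilde a)W^*=\hat v_1^*\Phi(\hat q\tilde a)\hat v_1=\hat v_1^*\hat p\,\tilde a\,\hat v_1=\tilde a .
    \]
    So $\Ad W\circ\Phi$ preserves the commutant of the elements $\tilde a$. By Lemma~\ref{commutant} it induces an automorphism of $\B(\ell^2(\kappa))$, and every such automorphism is $\Ad v$ for a unitary $v$. Composing with $\Ad\hat v^*$ proves the claim.
  \end{proof}

  It remains to show that $\Phi$ is now the identity. For this we use the familiar passage between equivalent corners (compare \cite[Lemma~4.1]{F.C} and \cite[\S3]{F.AC}). Let $q_0$ and $q$ be projections on $\ell^2(\kappa)$ of ranks $1$ and $\lambda$. Every element of $\hat q_0\Q\hat q_0$ has the form $\hat q_0\tilde a$, so $\Phi$ fixes this corner pointwise. Both $q_0\otimes1$ and $q\otimes1$ have rank $\lambda$, so there is $V\in\Q$ with $V^*V=\hat q_0$ and $VV^*=\hat q$. For $y\in\hat q\Q\hat q$ we get
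  \[
    \Phi(y)=\Phi(V)(V^*yV)\Phi(V)^*=UyU^*,
  \]
  where $U=\Phi(V)V^*$ is a unitary of $\hat q\Q\hat q$. This unitary commutes with each $\hat q\tilde a$, and with $\hat x$ whenever $x=qxq$. By Lemma~\ref{commutant} with $\mathcal H_0=q\ell^2(\kappa)$, it is a scalar multiple of $\hat q$. So $\Phi$ fixes $\hat q\Q\hat q$ pointwise.

  These corners cover $\I$. Hence for $y\in\Q$ and $j\in\I$ we have $(\Phi(y)-y)j=\Phi(yj)-yj=0$. No nonzero element annihilates $\I$, so $\Phi(y)=y$.
\end{proof}

\section{Large ideals and forcing}
\label{sec:forcing}

Finally we prove Theorem~\ref{forcing.intro}. Throughout this section $\kappa$ is regular and uncountable, and classes are taken modulo $\K_\kappa$. Martin's Axiom will reduce the problem to automorphisms built from diagonal unitaries, and a preliminary forcing will make all of those inner. The first lemma is an operator version of a result of Larson and McKenney (\cite{LM}), who used Q-sets to trivialize automorphisms of $\mathcal P(\omega_1)/[\omega_1]^{\le\aleph_0}$. We must also exclude continuous spectrum.

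\begin{lemma}
  \label{masa}
  Assume $\mathrm{MA}_\kappa$. Every automorphism $\theta$ of $\Q(\kappa,\kappa)$ agrees with an inner automorphism on the classes of diagonal operators.
\end{lemma}

\begin{proof}
  Since $\kappa<2^{\aleph_0}$, there are distinct reals $r_t\in[0,1]$ for $t<\kappa$. Define $z$ by $ze_t=r_te_t$, and lift $\theta[z]$ to an operator $w$ with $0\le w\le1$. We first show that
  \begin{equation}
    \label{borel}
    \theta[1_B(z)]=[1_B(w)]\qquad\text{for every Borel set }B\subseteq[0,1].
  \end{equation}
  Let $s(a)$ denote the range projection of a positive operator $a$. For any $y$, the operators $ay$ and $s(a)y$ have the same kernel, hence the same rank. Thus $[a]$ and $[s(a)]$ have the same right annihilator. A projection is determined by its right annihilator, so $\theta[a]=[b]$ implies $\theta[s(a)]=[s(b)]$ for positive $a$ and $b$. Taking $a$ to be a nonnegative continuous function of $z$ gives \eqref{borel} for open sets. Taking $a=\sum_n2^{-n}1_{B_n}(z)$ shows that the sets satisfying \eqref{borel} are closed under countable unions. They are also closed under complements, so \eqref{borel} follows.

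  Let $q_t=1_{\{r_t\}}(w)$ and $q_A=\sum_{t\in A}q_t$. We next show that $\theta[p_A]=[q_A]$ for every nonempty $A\subseteq\kappa$. Let $\mathcal N$ consist of the spectral measures of $z$ at the vectors $e_t$ with $t\notin A$, together with the spectral measures of $w$ at the vectors of an orthonormal basis of $\ker q_A$. Then $|\mathcal N|\le\kappa$, and $\nu(\{r_t\})=0$ for all $\nu\in\mathcal N$ and $t\in A$.

  Consider the poset whose conditions consist of a finite sequence $U_0,\dots,U_{k-1}$ of rational open intervals and a finite set $N\subseteq\mathcal N$. An extension may enlarge $N$, and may append intervals $U_n$ satisfying $\nu(U_n)<2^{-n}$ for all $\nu$ in the old set $N$. This poset is $\sigma$-centered, and for $t\in A$ one can always append an interval containing $r_t$. So $\mathrm{MA}_\kappa$ gives a sequence $(U_n)$ such that each $r_t$ with $t\in A$ lies in infinitely many $U_n$, and $\sum_n\nu(U_n)<\infty$ for each $\nu\in\mathcal N$. The set $B=[0,1]\cap\limsup_nU_n$ contains these $r_t$, and by the Borel--Cantelli lemma it is null for each $\nu\in\mathcal N$. Hence $1_B(z)=p_A$ and $1_B(w)=q_A$, and \eqref{borel} gives $\theta[p_A]=[q_A]$.

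  Let $A_0$ be the set of $t$ with $q_t=0$. Then $\theta[p_{A_0}]=0$, so $|A_0|<\kappa$. Also, fewer than $\kappa$ of the $q_t$ have rank at least two. Otherwise there would be two operators commuting with every $q_t$ whose commutator has rank $\kappa$, whereas the commutant of $\{\theta[p_A]:A\subseteq\kappa\}$ is abelian by Lemma~\ref{diagonal}(1).

  So $A_1=\{t:q_t\text{ has rank one}\}$ has complement of size less than $\kappa$, and $[q_{A_1}]=\theta[p_{A_1}]=1$. Let $v$ send $e_t$ to a unit vector in the range of $q_t$ for $t\in A_1$, and to $0$ for other $t$. Then $[v]$ is unitary, and $[vp_Av^*]=[q_{A\cap A_1}]=\theta[p_A]$ for all $A$. The projections $p_A$ span a norm-dense subspace of the diagonal operators, so we are done.
\end{proof}

\begin{lemma}
  \label{local}
  Assume $\mathrm{MA}_\kappa$. If $\Phi$ is an automorphism of $\Q(\kappa,\kappa)$ and $P$ is a fine partition, then $\Phi$ agrees with an inner automorphism on the image of $\D[P]$.
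\end{lemma}

\begin{proof}
  By coarsening $P$, we may assume that its classes are infinite. Identify the Hilbert space with $\ell^2(\kappa)\otimes\ell^2(\omega)$ so that $\D[P]$ is the commutant of the projections $p_A\otimes1$. By Lemma~\ref{straighten}(3) with $\mu=\kappa$, we may assume that $\Phi$ fixes every $\tilde a$. By Lemma~\ref{straighten}(2), $\Phi$ then restricts to an automorphism of $\{\hat x:x\in\B(\ell^2(\kappa))\}$, which is a copy of $\Q(\kappa,\kappa)$.

  By Lemma~\ref{masa}, after composing with some $\Ad\hat v^*$ we may assume that $\Phi$ also fixes $\hat x$ for every diagonal $x$. If $y\in\D[P]$, then each $\tilde m_{ii}[y]\tilde m_{jj}$ has the form $\hat x\tilde m_{ij}$ with $x$ diagonal. So $\Phi[y]=[y]$ by Lemma~\ref{straighten}(1).
\end{proof}

\begin{definition}
  For a fine partition $P$, let $E(P)$ be the set of pairs $s<t$ that lie in one class of $P$. A family of functions $\psi_P$ with domains $E(P)$, indexed by the fine partitions, is \emph{coherent} if any two of them disagree at fewer than $\kappa$ pairs of their common domain. It is \emph{trivial} if there is a function $\psi$, defined on all pairs $s<t<\kappa$, that disagrees with each $\psi_P$ at fewer than $\kappa$ pairs of $E(P)$.
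\end{definition}

Assume $\kappa^{<\kappa}=\kappa$. Let $\mathbb M$ be the poset of all sets of fewer than $\kappa$ pairwise disjoint pairs from $\kappa$, ordered by reverse inclusion. Let $\mathbb P$ be the product of $\kappa^{++}$ copies of $\mathbb M$, with supports of size less than $\kappa$. Then $|\mathbb M|=\kappa$, and $\mathbb P$ is ${<}\kappa$-closed and $\kappa^+$-cc, so it preserves cofinalities. The next lemma is modelled on Kamo's theorem that adding $\aleph_2$ Cohen reals trivializes coherent families indexed by $\omega^\omega$ (\cite{K}).

\begin{lemma}
  \label{trivial}
  Let $G\subseteq\mathbb P$ be generic over $V$.
  \begin{enumerate}
    \item In $V[G]$, every coherent family, with arbitrary values, is trivial.
    \item In any ccc extension of $V[G]$, every coherent $\T$-valued family is trivial.
  \end{enumerate}
\end{lemma}

\begin{proof}
  (1) Let $M_i$ be the set of disjoint pairs added at coordinate $i$. Adding singletons makes it a fine partition $P$ with $E(P)=M_i$. Write $\psi_i$ for the corresponding member of the given coherent family, and let
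  \[
    R=\{(i,j,e): i,j<\kappa^+,\ e\in M_i\cap M_j,\ \psi_i(e)\ne\psi_j(e)\}.
  \]
  By the chain condition, $R$ depends on at most $\kappa^+$ coordinates. So there is $k\ge\kappa^+$ such that $R\in W=V[G\rs(\kappa^{++}\setminus\{k\})]$. View $V[G]$ as the $\mathbb M$-generic extension of $W$ by $M_k$, and fix names in $W$ for $\psi_k$ and for the sequence of $\psi_i$ with $i<\kappa^+$. Choose $m_*$ in the generic filter forcing that $\check R$ satisfies the displayed definition.

  Say that a pair is \emph{above} $\epsilon$ if both its members are at least $\epsilon$. For each $i<\kappa^+$, there are $\epsilon_i<\kappa$ and $m_i\supseteq m_*$ in the generic filter such that $m_i$ forces $\dot\psi_i$ and $\dot\psi_k$ to agree at all common pairs above $\epsilon_i$. Since $|\mathbb M|=\kappa$, the pair $(m_i,\epsilon_i)$ has a constant value $(m,\epsilon)$ on some $T\subseteq\kappa^+$ of size $\kappa^+$. Increase $\epsilon$ so that $\bigcup m\subseteq\epsilon$.

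  If $i,j\in T$ and $e\in M_i\cap M_j$ is above $\epsilon$, then $m\cup\{e\}$ is a condition forcing $\dot\psi_i(e)=\dot\psi_k(e)=\dot\psi_j(e)$. Hence $(i,j,e)\notin R$. So there is one function $\psi$ on all pairs that agrees above $\epsilon$ with $\psi_i$ for every $i\in T$.

  Let $P$ be fine, and suppose that $Z=\{e\in E(P):\psi(e)\neq\psi_P(e)\}$ has size $\kappa$. Then $Z\in V[G\rs I]$ for some $I$ of size $\kappa$. Choose $i\in T\setminus I$. As $P$ is fine, $Z$ has members above every ordinal less than $\kappa$. As $M_i$ is generic over $V[G\rs I]$, it follows that $|Z\cap M_i|=\kappa$. But $\psi=\psi_i=\psi_P$ at all but fewer than $\kappa$ pairs of $M_i\cap E(P)$, a contradiction.

  (2) Work in $V[G]$, below a condition of the ccc poset forcing that $(\dot\varphi_P)$ is a coherent $\T$-valued family. For fine $P\in V[G]$ and $e\in E(P)$, let $\psi_P(e)$ be the sequence of Boolean values of the statements $\dot\varphi_P(e)\in O$, where $O$ ranges over the open arcs with rational angles as endpoints. By the ccc, for any $P,P'$ there is a single $\epsilon<\kappa$ above which $\dot\varphi_P$ and $\dot\varphi_{P'}$ are forced to agree. So $(\psi_P)$ is coherent, and by (1) it is trivialized by some $\psi$.

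  In the extension, set $\varphi(e)=\varphi_P(e)$ if $P\in V[G]$ is such that $e\in E(P)$ and $\psi_P(e)=\psi(e)$. This does not depend on $P$. If there is no such $P$, set $\varphi(e)=1$. Then $\varphi$ disagrees with $\varphi_P$ at fewer than $\kappa$ pairs for each $P\in V[G]$.

  It remains to note that each fine partition in the extension refines a fine partition in $V[G]$. Given a name for one, join $s$ and $t$ if some condition forces them into the same class. By the ccc this graph has countable degrees, and its components form the required partition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{forcing.intro}]
  Force with $\mathbb P$, and then force $\mathrm{MA}_\kappa$ with the usual ccc iteration. Let $\Phi$ be an automorphism of $\Q(\kappa,\kappa)$ in the resulting model. By Lemma~\ref{masa}, we may assume that $\Phi$ fixes every $[p_A]$. By Lemmas~\ref{local} and~\ref{diagonal}(1), for each fine $P$ there is $f_P:\kappa\to\T$ such that $\Phi$ agrees with $\Ad[u_{f_P}]$ on the image of $\D[P]$.

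  Put $\varphi_P(s,t)=f_P(s)/f_P(t)$ for $(s,t)\in E(P)$. Comparing two partitions with a common fine coarsening, we see from Lemma~\ref{diagonal}(2) that this family is coherent. By Lemma~\ref{trivial}(2) it is trivialized by some $\varphi$, which we may take to be $\T$-valued.

  There is $\epsilon<\kappa$ such that
  \[
    \varphi(r,s)\varphi(s,t)=\varphi(r,t)\qquad\text{whenever }\epsilon\le r<s<t .
  \]
  Otherwise the identity fails on $\kappa$ pairwise disjoint triples. These are classes of a fine partition $P$, and $\varphi_P$ satisfies the identity on each of them, contradicting the choice of $\varphi$.

  Let $f(t)=1/\varphi(\epsilon,t)$ for $t>\epsilon$, and $f(t)=1$ otherwise. Then $\varphi(s,t)=f(s)/f(t)$ for $\epsilon<s<t$. Hence $f/f_P$ is almost constant on $P$ for every fine $P$, and Lemma~\ref{gluing}(1) gives $\Phi=\Ad[u_f]$.

  For the last assertion of the theorem, start with a model of GCH. There $\Q(\aleph_1,\aleph_1)$ has outer automorphisms by \cite{FMS}, and in the extension just described it has none.
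\end{proof}

\end{document}
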